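\documentclass[twoside,10pt]{amsart}
\usepackage[matrix,arrow]{xy}
\usepackage{amssymb,amsmath}

\title{Mixed Weil cohomologies and the classification of K\"unneth theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{dff}{Definition}
\newtheorem{paragr}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\KK}{\mathbf K}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\renewcommand{\AA}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Sm}{\mathit{Sm}}
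\newcommand{\SH}{\mathit{SH}}
\newcommand{\DM}{\mathit{DM}}
\newcommand{\DMgm}{\mathit{DM}_{\mathit{gm}}}
\newcommand{\Deff}{D^{\mathit{eff}}_{\AA^1}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathbf R\mathrm{Hom}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sper}{\operatorname{Sper}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\op}{\mathit{op}}
\newcommand{\To}{\longrightarrow}

\begin{document}

\begin{abstract}
Let $S$ be a noetherian scheme of finite dimension and $\KK$ a field of
characteristic zero. We classify the presheaves of commutative differential
graded $\KK$-algebras on smooth $S$-schemes which satisfy excision and the
K\"unneth formula, with no further axiom. There are five classes: realizations
of the motives over a residue field of $S$, cohomology of real points,
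birational theories, functions on the points with values in a profinite local
ring, and functions on a jet space. It follows that the finiteness, duality and
realization theorems of Cisinski and D\'eglise hold without the homotopy axiom,
with a weaker stability axiom, and for all smooth schemes over any such base.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Cisinski and D\'eglise showed in \cite{CD} that the formalism expected of a Weil
cohomology follows from five axioms. These bear on a presheaf $E$ of commutative
differential graded algebras over a field $\KK$ of characteristic zero, defined
on the smooth schemes over a base $S$. Three of them prescribe the cohomology of
a particular scheme: that of $S$ is $\KK$ (\emph{Dimension}), that of $\AA^1$ is
$\KK$ (\emph{Homotopy}), and that of $\Gm$ is $\KK\oplus\KK[-1]$
(\emph{Stability}). The other two are excision and the K\"unneth formula. Such
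an $E$ is called a mixed Weil theory. When $S$ is the spectrum of a perfect
field, they prove finiteness and Poincar\'e duality for all smooth schemes, and
they construct a realization of Voevodsky's motives. Over a regular base, their
method reaches the schemes whose motive has a strong dual, such as the
projective ones. This condition already fails for some smooth schemes over a
discrete valuation ring \cite[Corollary 3.2.7]{CD}.

These results have been extended in several ways. The six operations were added
in \cite[\S 17.2]{TCMM}. Ayoub \cite{Ayoub} allows any ground field and ring
spectra as coefficients, and identifies his Weil cohomology theories with
realization functors. Annala, Hoyois and Iwasa \cite{AHI} obtain duality for
smooth projective schemes without homotopy invariance, for theories which are
representable by their motivic spectra. In all these works the Tate object is
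assumed to be invertible, and finiteness for all smooth schemes is obtained only
for homotopy invariant theories over a field.

In this paper we drop the three numerical axioms and the hypothesis on the base,
and we determine what remains. Let $S$ be a noetherian scheme of finite
dimension. We write $H^*(X,E)$ for the cohomology of $E(X)$, and $H^*_Z(X,E)$
for that of the homotopy fiber of $E(X)\to E(X-Z)$.

\begin{dff}
A \emph{K\"unneth theory} over $S$ is a presheaf $E$ of commutative differential
graded $\KK$-algebras on smooth $S$-schemes, with $H^*(S,E)\neq0$, which has the
following two properties.
\begin{enumerate}
\item[] \textit{Excision}.--- One has $H^*(\varnothing,E)=0$, and
$H^*_Z(X,E)\to H^*_{f^{-1}(Z)}(Y,E)$ is bijective whenever $f:Y\to X$ is \'etale
and is an isomorphism over the closed subscheme $Z$.
\item[] \textit{K\"unneth formula}.--- For all $X$ and $Y$, the map
$$H^*(X,E)\otimes_\KK H^*(Y,E)\To H^*(X\times_SY,E)$$
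is bijective.
\end{enumerate}
\end{dff}

Our first result strengthens Theorems 1 and 3 of \cite{CD}. As there, $(p)$
denotes the twist by the $p$-th power of the dual of $H^1(\Gm,E)$. We write
$\DM_B(S)$ for the category of Beilinson motives \cite{TCMM}, $H^q(X,\QQ(p))$
for the cohomology which it defines, and $D^b(\KK)$ for the category of
complexes with finite dimensional total cohomology.

\begin{thmm}\label{thm1}
Let $E$ be a K\"unneth theory over $S$ such that $H^0(\Gm,E)$ is finite
dimensional and $H^1(\Gm,E)\neq0$. Then $E$ satisfies the dimension, homotopy
and stability axioms. There are a point $s$ of $S$ and a mixed Weil theory $F$
over the perfect closure $k$ of $\kappa(s)$ such that $E(X)\simeq F(X_k)$,
naturally in $X$. The following properties hold for every smooth $S$-scheme $X$.
\begin{itemize}
\item[1.] \emph{Finiteness}.--- The vector space $\bigoplus_nH^n(X,E)$ has
finite dimension.
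\item[2.] \emph{Cycle class map}.--- There are natural multiplicative maps
$H^q(X,\QQ(p))\to H^q(X,E)(p)$.
\item[3.] \emph{Compact support}.--- There are groups $H^q_c(X,E)$,
contravariant for proper morphisms and covariant for open immersions, and maps
$H^q_c(X,E)\to H^q(X,E)$ which are bijective if $X$ is proper over $S$.
\item[4.] \emph{Poincar\'e duality}.--- If $X$ has pure relative dimension $d$,
there is a perfect pairing
$$H^q_c(X,E)(p)\otimes_\KK H^{2d-q}(X,E)(d-p)\To\KK\,.$$
\item[5.] \emph{Realization}.--- The complex $E(X)$ is dual to the image of the
motive of $X$ under a symmetric monoidal exact functor, independent of $X$, from
all the compact objects of $\DM_B(S)$ to $D^b(\KK)$.
\end{itemize}
\end{thmm}

We deduce this from a description of all K\"unneth theories.

\begin{thmm}[Classification]\label{thm2}
Every K\"unneth theory $E$ over $S$ belongs, up to quasi-isomorphism of
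presheaves of algebras, to exactly one of the following classes.
\begin{itemize}
\item[(a)] \emph{Motivic}.--- $E(X)=\Phi(M(X_k))^\vee$, where $k$ is the perfect
closure of a residue field of $S$ and $\Phi:\DMgm(k,\QQ)\to D^b(\KK)$ is a
symmetric monoidal exact functor of $\infty$-categories.
\item[(b)] \emph{Real}.--- $E(X)$ is the algebra of semialgebraic cochains of
$X(L)$, where $L$ is the real closure of a residue field of $S$ for some
ordering.
\item[(c)] \emph{Birational}.--- $E(X)=F(X_s)$, where $s\in S$ and $F$ is a
K\"unneth theory over $\kappa(s)$ which inverts dense open immersions.
\item[(d)] \emph{Profinite}.--- $E(X)$ is the algebra of locally constant Galois
equivariant maps $X(\oo)\to\overline\KK$, where $\oo$ is a profinite local ring
over $S$ with a continuous action of $\mathrm{Gal}(\overline\KK/\KK)$ over $S$.
\item[(e)] \emph{Infinitesimal}.--- $E(X)$ is the algebra of derived functions
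on the space of $S$-morphisms from a formal point to $X$; the formal point is
given by a differential graded coalgebra with local cohomology
(see \ref{defjet}).
\end{itemize}
Conversely, each of these constructions gives a K\"unneth theory.
\end{thmm}

For instance, class (d) contains the locally constant functions on $X(\ZZ_p)$,
and class (e) contains Hodge cohomology and the functions on arc spaces. The
multiplicative group turns out to control every theory which is not birational.

\begin{thmm}[Finiteness]\label{thm3}
For a K\"unneth theory $E$ which is not birational, the following conditions are
equivalent.
\begin{itemize}
\item[(i)] $H^*(\Gm,E)$ is finite dimensional.
\item[(ii)] $H^*(X,E)$ is finite dimensional for every smooth $S$-scheme $X$.
\item[(iii)] $E$ is motivic, real, or profinite with $\oo$ finite.
\end{itemize}
\end{thmm}

\begin{thmm}[Comparison]\label{thm4}
Let $u:E\to E'$ be a morphism of K\"unneth theories, with $E$ not birational.
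Then $u$ is a quasi-isomorphism on all smooth $S$-schemes if and only if it is
one on $\Gm$ and on the open subschemes of $S$.
\end{thmm}

The examples of \S\ref{secex} show that birational theories must be excluded
from Theorems \ref{thm3} and \ref{thm4}. They also show that Theorem \ref{thm1}
fails if either condition on $\Gm$ is omitted, or if excision is only required
for open immersions. We do not enumerate the functors $\Phi$ in (a) or the
functors $F$ in (c), and we do not treat coefficients of positive
characteristic.

\bigskip

The paper has three parts. The first deals with homotopy invariant theories. The
K\"unneth formula singles out a point of $S$, and the theory descends to this
point by the localization argument which \cite[3.2.8]{CD} applies to
Monsky--Washnitzer cohomology. Voevodsky's remark on cyclic permutations then
shows that the Tate object has dimension at most one. When it has dimension one
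we are on known ground: class (a) is obtained essentially as in \cite{CD,Ayoub},
and class (b) comes from a theorem of Bachmann \cite{Bachmann}.

The second part contains the main work. We show that if $H^*(\AA^1,E)\neq\KK$,
its spectrum is a \emph{local} ring scheme $R$, and that excision forces
$H^*(X,E)$ to be the algebra of functions on $X(R)$ for affine $X$. The idea of
encoding a cohomology in the ring object attached to $\AA^1$ comes from the
theory of ring stacks; see \cite{Drinfeld,LiMondal,LahotiManam,Aoki}. The
structure of $R$ is a relative of Greenberg's results on algebraic rings
\cite{Greenberg}. Class (e) is an algebraic counterpart of the description of
product preserving functors on manifolds by Weil algebras
\cite[Chapter VIII]{KMS}.

The third part assembles the proofs of the four theorems and gives the examples.

\section{Homotopy invariant theories}

Smooth schemes are separated and of finite type over the base. Since $\KK$ has
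characteristic zero, presheaves of commutative differential graded algebras up
to objectwise quasi-isomorphism are the same as presheaves with values in the
$\infty$-category $\CAlg(\KK)$ of commutative algebras in $D(\KK)$
\cite[4.5.4.7 and 1.3.4.25]{HA}. We use the second language, and all operations
on complexes are derived. A \emph{graded algebra} is a $\ZZ$-graded,
graded-commutative $\KK$-algebra.

\subsection{The support of a theory}

\begin{paragr}
We say \emph{theory} for K\"unneth theory, and write $H(X)$ and $H_Z(X)$ for
$H^*(X,E)$ and $H^*_Z(X,E)$. Excision amounts to Nisnevich descent, so a theory
is determined by its values on affine schemes
\cite[Proposition 1.1.10]{CD}. The Mayer--Vietoris sequence and the K\"unneth
formula give
\begin{equation}\label{kunsupp}
H_Z(X)\otimes H_{Z'}(X')\simeq H_{Z\times Z'}(X\times X')\,.
\end{equation}
If $E(Y)=0$ and $X$ maps to $Y$, then $E(X)=0$, being an algebra over $E(Y)$.
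Extending the field $\KK$ turns a theory into a theory. We call $E$
\emph{homotopy invariant} if $H(\AA^1)=\KK$; then $H(X\times\AA^1)=H(X)$ for all
$X$.
\end{paragr}

\begin{lm}\label{support}
Let $E$ be a theory. There is a unique point $s\in S$ such that, for $U$ open in
$S$, one has $E(U)=\KK$ if $s\in U$ and $E(U)=0$ otherwise. If $s\in U$, then
$E(X)\simeq E(X_U)$ for all $X$.
\end{lm}

\begin{proof}
As $U\times_SU=U$, the multiplication $H(U)\otimes H(U)\to H(U)$ is bijective.
Thus $a\otimes1=1\otimes a$ for every $a$, and $H(U)$ is $0$ or $\KK$. By
Mayer--Vietoris there is a largest open subset $U_0$ with $E(U_0)=0$. Its
complement $Z$ is not empty, and $E(U)=\KK$ exactly when $U$ meets $Z$. Since
$E(U\cap U')=E(U)\otimes E(U')$, the set $Z$ is irreducible. We take for $s$ its
generic point. The last assertion is the K\"unneth formula for $X\times_SU$.
\end{proof}

We call $s$ the \emph{support} of $E$.

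\begin{prop}\label{point}
Let $E$ be a homotopy invariant theory with support $s$. There is a homotopy
invariant theory $E_s$ over $\kappa(s)$ with $E(X)\simeq E_s(X_s)$, naturally in
$X$ and in morphisms of such theories with support $s$.
\end{prop}

\begin{proof}
The presheaf $E$ is a commutative algebra in the category $\Deff(S,\KK)$ of
homotopy invariant Nisnevich sheaves of complexes. Let $E_s$ be its inverse
image in $\Deff(\kappa(s),\KK)$, which is again a commutative algebra. Let
$i:Z\to S$ be the reduced closure of $s$. As $E$ vanishes over $S-Z$, the
localization theorem of Morel and Voevodsky
(\cite[\S 3, Theorem 2.21]{MV}, \cite[\S 6.2]{TCMM}) gives $E\simeq i_*i^*E$.
The inverse image to the generic point of $Z$ is computed by a colimit over the
open neighbourhoods $U$ of $s$. Hence, by Lemma \ref{support},
$$E_s(X_s)\simeq\varinjlim_U\,(i^*E)(X_{U\cap Z})\simeq\varinjlim_UE(X_U)
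\simeq E(X)\,.$$
In particular the K\"unneth formula holds for $E_s$ on schemes of the form
$X_s$. This class is stable under passage to open subschemes. Every smooth
$\kappa(s)$-scheme has a finite open covering by members of it, as one sees by
lifting local equations with an invertible Jacobian minor. The K\"unneth formula
for $E_s$ follows by Mayer--Vietoris.
\end{proof}

\subsection{The Tate object}

In the rest of this part, $E$ is a homotopy invariant theory over a field $k$.
We put $T=H_{\{0\}}(\AA^1)$, so that $T=(H(\Gm)/\KK)[-1]$.

\begin{lm}\label{dimT}
The dimension of $T$ is at most one.
\end{lm}

\begin{proof}
By homotopy invariance, elementary matrices act trivially on
$H_{\{0\}}(\AA^n)=T^{\otimes n}$. Hence so does $SL_n(\ZZ)$, and in particular
the cyclic permutation acts trivially on $T^{\otimes3}$. If $v$ and $w$ were
independent homogeneous elements, this permutation would move
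$v\otimes v\otimes w$.
\end{proof}

\begin{prop}\label{birational}
If $T=0$, then $E$ inverts dense open immersions.
\end{prop}

\begin{proof}
Let $Z\subset X$ be closed and nowhere dense. We must prove that $H_Z(X)=0$.
Restricting $E$ to the schemes defined over a subfield of definition of $(X,Z)$,
we may assume that $k$ is finitely generated over its prime field $k_0$. Put
$r=\dim_k\Omega^1_{k/k_0}$.

Suppose first that $Z$ has codimension $>r$, and let $z$ be a generic point of
$Z$. As $k_0$ is perfect, $\mm_z/\mm_z^2$ injects into
$\Omega^1_{X/k_0}\otimes\kappa(z)$. Its map to $\Omega^1_{X/k}\otimes\kappa(z)$
therefore has a kernel of dimension at most $r$, and is not zero. So, in a
neighbourhood $U$ of $z$, the set $Z$ lies in a hypersurface $Y$ which is smooth
over $k$. After shrinking $U$, the pairs $(U,Y)$ and $(Y\times\AA^1,Y)$ have a
common \'etale neighbourhood \cite[\S 3, proof of Lemma 2.28]{MV}. Excision and
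\eqref{kunsupp} give $H_{Z\cap U}(U)\simeq H_{Z\cap U}(Y)\otimes T=0$. Thus
$H_Z(X)=H_{Z-U}(X)$, and this vanishes by noetherian induction.

In general $H_Z(X)^{\otimes(r+1)}=H_{Z^{r+1}}(X^{r+1})$, which is zero by the
first case.
\end{proof}

\subsection{Motivic and real theories}

\begin{paragr}\label{facts}
We use the following results on the rational stable homotopy category
$\SH(k)_\QQ$. Let $k'$ be the perfect closure of $k$.
\begin{itemize}
\item[(i)] A symmetric monoidal functor from $\Sm/k$ to a presentably symmetric
monoidal stable $\infty$-category, which satisfies Nisnevich excision and
homotopy invariance and inverts $\AA^1/\Gm$, extends to a symmetric monoidal
colimit preserving functor on $\SH(k)$ \cite[Corollary 2.39]{Robalo}.
\item[(ii)] One has $\SH(k)_\QQ\simeq\SH(k')_\QQ$, and the compact objects of
this category have strong duals \cite{EK}.
\item[(iii)] The switch of the two factors of $(\AA^1/\Gm)^{\otimes2}$ is an
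involution of the unit, which splits $\SH(k')_\QQ$ into two factors. The one
where it is the identity is $\DM(k',\QQ)$
\cite[Theorems 16.1.4 and 16.2.13]{TCMM}.
\item[(iv)] Let $\rho:S^0\to\Gm$ be given by the points $1$ and $-1$. Then
$\SH(k)[\rho^{-1}]$ is equivalent, as a symmetric monoidal category, to the
category of sheaves of spectra on the profinite set $\Sper k$ of orderings of
$k$. A sheaf represents the cohomology of its inverse images on the real spectra
of the smooth $k$-schemes \cite[Theorem 35 and its proof]{Bachmann}.
\end{itemize}
For $X$ over a real closed field $L$, the semialgebraic cochains of $X(L)$ are
the derived sections of the constant sheaf $\KK$ on the real spectrum of $X$;
see \cite{Scheiderer}.
\end{paragr}

\begin{lm}\label{extension}
If $\dim T=1$, there is a symmetric monoidal colimit preserving functor
$\Phi:\SH(k)_\QQ\to D(\KK)$ which sends compact objects to $D^b(\KK)$ and
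satisfies $E(X)\simeq\Phi(\Sigma^\infty X_+)^\vee$. Moreover, a morphism from
$E$ to a homotopy invariant theory $E'$ which is bijective on $T$ is an
isomorphism.
\end{lm}

\begin{proof}
Let $\mathcal D$ be the thick tensor subcategory of $D(\KK)$ generated by the
$E(X)$ and by the inverse of the Tate object. It is essentially small. The
K\"unneth formula makes $E$ a symmetric monoidal functor
$\Sm/k\to\mathcal D^\op\subset\mathrm{Ind}(\mathcal D^\op)$, from which the
algebra structures are recovered by means of the diagonals. By \ref{facts}(i) it
extends to $\SH(k)$, and then to $\SH(k)_\QQ$, and compact objects go to
$\mathcal D^\op$. By \ref{facts}(ii) their images have strong duals, so they lie
in $D^b(\KK)^\op$. We get $\Phi$ by composing with the duality of $D^b(\KK)$ and
extending by colimits.

For the second assertion, apply the same argument to the morphism $E\to E'$,
seen as a functor to $\Fun(\Delta^1,D(\KK))$ with its objectwise tensor product.
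Each arrow $E(X)\to E'(X)$ then has a strong dual in this category. Such an
arrow is invertible, because a monoidal natural transformation is invertible on
objects with a strong dual.
\end{proof}

\begin{prop}\label{parity}
Assume that $\dim T=1$. Then $E$ is motivic if $T$ lies in even degree, and real
if $T$ lies in odd degree.
\end{prop}

\begin{proof}
The switch acts on $T\otimes T$ by $(-1)^{\deg T}$. In the even case, $\Phi$
therefore factors through $\DM(k',\QQ)$, and we restrict it to compact objects.

Suppose the degree is odd. The switch of $\AA^2$ differs from
$\mathrm{diag}(-1,1)$ by an element of $SL_2(\ZZ)$, so $y\mapsto-y$ acts by $-1$
on $H(\Gm)/\KK$. Let $\chi$ span the kernel of the evaluation $H(\Gm)\to\KK$ at
$1$. Writing $\chi(f)$ for $f^*\chi$, we have on $\Gm\times\Gm$
$$\chi(xy)=\chi(x)+\chi(y)+\lambda\,\chi(x)\chi(y)$$
for some $\lambda\in\KK$. Taking $x=-1$ gives $1+\lambda\chi(-1)=-1$. Hence
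$\chi(-1)\neq0$, which means that $\Phi$ inverts $\rho$.

By \ref{facts}(iv), the image of $\KK$ under the right adjoint of $\Phi$
corresponds to a sheaf of commutative algebras on $\Sper k$. It represents $E$,
so its algebra of global sections is $\KK$. In each partition of $\Sper k$ into
open subsets, exactly one member therefore has nonzero sections. Thus this sheaf
is the skyscraper with stalk $\KK$ at some ordering. If $L$ is the corresponding
real closure, the fiber of the real spectrum of $X$ over this ordering is the
real spectrum of $X_L$. So $E$ is real.
\end{proof}

\section{Theories attached to a local ring}

By Lemma \ref{support}, we may replace $S$ by an affine neighbourhood of the
support. \emph{In this part, $S=\Spec A$.}

\subsection{The ring scheme of a theory}

\begin{paragr}\label{defR}
Let $E$ be a presheaf of commutative algebras on smooth affine $S$-schemes, with
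$E(S)=\KK$, which satisfies the K\"unneth formula. We do not assume excision in
this subsection. Put $\HH=H(\AA^1)$. For $a\in\HH$ and $f\in\OO(X)$, we write
$a(f)=f^*a\in H(X)$. For a graded algebra $C$, let
$$R(C)=\Hom(\HH,C)$$
be the set of morphisms of graded algebras. As $H(\AA^n)=\HH^{\otimes n}$, the
$A$-algebra structure of the scheme $\AA^1$ makes $R(C)$ a commutative
$A$-algebra.

If $X$ is the zero scheme of a morphism $\AA^N\to\AA^c$, the functor
$C\mapsto X(R(C))$ is represented by the graded algebra
$$\OO_R(X)=\HH^{\otimes N}\otimes_{\HH^{\otimes c}}\KK$$
(with the ordinary tensor product). For $X$ smooth and affine, the morphism of
$A$-algebras $\OO(X)\to R(H(X))$ which sends $f$ to $f^*$ defines a natural map
\begin{equation}\label{theta}
\theta_X:\OO_R(X)\To H(X)\,.
\end{equation}
It is bijective for $X=\AA^n$.

The algebra $\HH$ has two cocommutative coproducts, $a\mapsto a(x+y)$ and
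$a\mapsto a(xy)$. It is a Hopf algebra for the first. Let $P$ be its space of
primitive elements. For $p\in P$, the element $p(xy)$ is primitive in each
variable by distributivity, so it lies in $P\otimes P$. Thus $P$ is a graded
coalgebra, with counit $p\mapsto p(1)$.
\end{paragr}

\begin{df}\label{deflocal}
A nonzero graded cocommutative coalgebra is \emph{local} if the dual of each of
its nonzero finite dimensional graded subcoalgebras is a local algebra with
residue field $\KK$. It then has a unique grouplike element, of degree zero.

We say that $R$ is \emph{local} in each of the following two cases, and we
define an element $t\in\HH^0$.
\begin{itemize}
\item[(I)] $\HH$ is the algebra $\mathcal C(\oo)$ of locally constant
$\KK$-valued functions on a profinite local ring $\oo$, with the coproducts
given by the operations of $\oo$. Here $t$ is the characteristic function of
$\oo^\times$.
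\item[(II)] $\HH=\Sym(P)$ and $P$ is local. Here $t$ is the grouplike element of
$P$.
\end{itemize}
\end{df}

\begin{paragr}\label{hensel}
Suppose that $R$ is local. In case (I), let $\overline R(C)$ be the ring of
locally constant maps from $\Spec C^0$ to the residue field of $\oo$. In case
(II), let $\overline R(C)=C^0$. In both cases there is a morphism of rings
$R(C)\to\overline R(C)$, whose kernel consists of the maps $\HH\to C$ which kill
$t$.

Moreover, $R(C)$ is an inverse limit of nilpotent extensions of
$\overline R(C)$. In case (I), these are the rings of locally constant maps from
$\Spec C^0$ to the nonzero discrete quotients of $\oo$. In case (II), they are
the rings $(P_\lambda^\vee\otimes C)^0$, where $P_\lambda$ runs through the
nonzero finite dimensional graded subcoalgebras of $P$. Hence, for an \'etale
morphism $W\to Y$ of affine $S$-schemes,
\begin{equation}\label{lift}
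W(R(C))=W(\overline R(C))\times_{Y(\overline R(C))}Y(R(C))\,.
\end{equation}
In case (II), $f\mapsto t(f)$ is a morphism of rings. On $S$ it gives a morphism
$\sigma:A\to\KK$. If $Y_\sigma$ denotes the fiber of $Y$ at this point,
\eqref{lift} reads
\begin{equation}\label{etalebc}
\OO_R(W)=\OO_R(Y)\otimes_{\OO(Y_\sigma)}\OO(W_\sigma)\,.
\end{equation}
\end{paragr}

\subsection{Locality}

Here $E$ is a theory and $\KK$ is algebraically closed.

\begin{lm}\label{hopf}
There is a profinite ring $\oo$, possibly zero, such that
$\HH=\mathcal C(\oo)\otimes\Sym(P)$, the two coproducts of $\mathcal C(\oo)$
being given by the operations of $\oo$.
\end{lm}

\begin{proof}
By the theorem of Cartier and Kostant \cite[Theorem 3.3]{Kostant}, a
cocommutative Hopf superalgebra over $\KK$ is the smash product of the algebra
of its group $\Gamma$ of grouplike elements and the enveloping algebra of its
primitive elements. As $\HH$ is also commutative, we get
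$\HH=\KK[\Gamma]\otimes\Sym(P)$. A grouplike element $\chi$ has degree zero, as
one sees from its components of highest and lowest degree.

Write $\chi(xy)=\sum a_i(x)b_i(y)$, a finite sum. For $n\in\ZZ$, the element
$\chi^n=\chi(ny)$ lies in the span of the $b_i$. Distinct grouplike elements are
linearly independent, so $\chi$ has finite order. Therefore
$\KK[\Gamma]=\mathcal C(\oo)$ for the profinite group
$\oo=\Hom(\Gamma,\KK^\times)$.

The grading by symmetric powers shows that $\mathcal C(\oo)^{\otimes n}$ is the
span of the idempotents of degree zero of $\HH^{\otimes n}$. So the second
coproduct also preserves $\mathcal C(\oo)$, and $\oo$ is a topological ring.
Each open subgroup $U$ contains the open ideal $\{a\mid\oo a\subset U\}$. Thus
$\oo$ is a profinite ring.
\end{proof}

\begin{paragr}\label{koszul}
We call \emph{residual element of the first kind} the characteristic function of
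the complement of an open maximal ideal of $\oo$. We call \emph{residual element
of the second kind} a grouplike element of the coalgebra $P$. A residual element
$t$ has degree zero and satisfies
$$t(xy)=t(x)t(y)\,,\qquad t(1)=1\,,\qquad t(0)=0\,.$$
In particular, $t(f)$ is invertible whenever $f$ is.

Let $f_1,\dots,f_c\in\OO(Y)$, let $t_1,\dots,t_c$ be residual elements, and put
$u_j=t_j(f_j)$. Let $Q_j$ be the direct factor $(1-u_j)E(Y)$ if $t_j$ is of the
first kind, and the cone of multiplication by $u_j$ on $E(Y)$ otherwise. Let $Q$
be the tensor product of the $Q_j$ over $E(Y)$. It receives a map from $E(Y)$.
For a smooth $S$-scheme $U$ over $Y$, put $Q_U=Q\otimes_{E(Y)}E(U)$. This
vanishes if some $f_j$ is invertible on $U$. By Mayer--Vietoris, we get:
\begin{equation}\label{vanish}
Q_U=0\quad\text{if the $f_j$ have no common zero on $U$.}
\end{equation}
\end{paragr}

\begin{prop}\label{local}
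If $E$ is not homotopy invariant, then $R$ is local.
\end{prop}

\begin{proof}
If $\oo\neq0$, there is a residual element of the first kind, and $\oo$ is local
if there is only one. A finite dimensional graded algebra is a product of local
ones with residue field $\KK$, since its homogeneous elements of nonzero degree
are nilpotent. So if $P\neq0$, there is a residual element of the second kind,
and $P$ is local if there is only one. As $\HH\neq\KK$, it is enough to show
that there cannot be two distinct residual elements $t_1$ and $t_2$.

Suppose there are. Apply \ref{koszul} to $Y=\AA^1$, $f_1=x$ and $f_2=1-x$. Then
$Q=0$ by \eqref{vanish}. On the other hand, those $t_j$ which lie in $P$ are
linearly independent, so they are among a set of free generators of $\HH$ over
$\mathcal C(\oo)$. If $t_2\in P$, then $u_2=1-t_2$. Thus $u_1$ is either an
idempotent or a nonzero divisor, according to its kind, and the same holds for
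$u_2$ modulo $u_1$. It follows that $H^*(Q)=\HH/(u_1,u_2)$.

This quotient is not zero. That is clear if one of the $t_j$ lies in $P$. If
they come from maximal ideals $\mm_1\neq\mm_2$, it holds because there is an
$a\in\mm_1$ with $1-a\in\mm_2$. This is a contradiction.
\end{proof}

\subsection{The cohomology of affine schemes}

\begin{paragr}\label{standard}
A closed subscheme $X\subset\AA^N$ is \emph{standard smooth} if it is defined by
equations $f_1,\dots,f_c$ such that
$\delta=\det(\partial f_i/\partial x_j)_{i,j\leq c}$ is invertible on $X$. Every
smooth affine $S$-scheme is a retract of a standard smooth one
\cite[Tag 07CH]{Stacks}.
\end{paragr}

\begin{thm}\label{affine}
Let $E$ be a theory which is not homotopy invariant. Then
$\theta_X:\OO_R(X)\to H(X)$ is bijective for every smooth affine $S$-scheme $X$.
\end{thm}

\begin{proof}
We may assume that $\KK$ is algebraically closed, so that $R$ is local, and that
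$X$ is standard smooth. The projection $\AA^N\to\AA^{N-c}$ on the last
coordinates is \'etale on $X$. So $W'=\AA^N\times_{\AA^{N-c}}X$ is affine and
\'etale over $\AA^N$. The inverse image of $X\subset\AA^N$ in $W'$ is the
disjoint union of the diagonal and of another closed subscheme. Let
$W\subset W'$ be obtained by inverting a function equal to $1$ on the former and
to $0$ on the latter. Then $W\to\AA^N$ is \'etale and is an isomorphism over
$X$, and the second projection $p:W\to X$ is a retraction of $X\subset W$.

Form the $E(\AA^N)$-module $Q$ of \ref{koszul} from the elements $u_j=t(f_j)$.
We make four observations.
\begin{itemize}
\item[(1)] One has $H^*(Q)=\OO_R(\AA^N)/(u)$. In case (I) this is clear. In case
(II), $\HH^{\otimes N}$ is free over its subalgebra
$\KK[t(x_1),\dots,t(x_N)]=\OO(\AA^N_\sigma)$, in which the $u_j$ are the
equations of $X_\sigma$. They form a regular sequence at each point of
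$X_\sigma$. So their Koszul homology on $\HH^{\otimes N}$ vanishes in positive
degrees, and the finite Koszul spectral sequence gives the claim.
\item[(2)] The map $Q\to Q_W$ is invertible. This follows from excision along
$X$, since $Q_{\AA^N-X}=Q_{W-X}=0$ by \eqref{vanish}.
\item[(3)] The map $\iota:H(X)\to H^*(Q_X)$ is injective, since the $u_j$
restrict to $t(0)=0$ on $X$.
\item[(4)] The map $\OO_R(\AA^N)/(u)\to\OO_R(W)/(u)$ is bijective. Indeed, these
algebras represent the $R(C)$-points of $\AA^N$ and of $W$ whose reduction to
$\overline R(C)$ lies in $X$, so \eqref{lift} applies.
\end{itemize}
The maps $\theta$ give a commutative diagram
$$\xymatrix{
\OO_R(\AA^N)/(u)\ar[r]^\sim\ar[d]_\sim&\OO_R(W)/(u)\ar[r]\ar[d]^\beta&
\OO_R(X)\ar[d]^{\iota\theta_X}\\
H^*(Q)\ar[r]^\sim&H^*(Q_W)\ar[r]&H^*(Q_X)}$$
which shows that $\beta$ is bijective. Let $\gamma:H(X)\to H^*(Q_W)$ be induced
by $p^*$. Then $\gamma\theta_X=\beta p^*$, and $p^*$ is a section of the upper
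right arrow. Hence $\theta_X$ is injective. Given $h\in H(X)$, write
$\gamma(h)=\beta(a)$. In $H^*(Q_X)$ this becomes $\iota(h)=\iota\theta_X(a|_X)$,
so $h=\theta_X(a|_X)$ by (3).
\end{proof}

\begin{cor}\label{profinite}
A theory which is not homotopy invariant is either profinite or satisfies
condition \emph{(II)} of Definition \ref{deflocal}.
\end{cor}

\begin{proof}
Apply Proposition \ref{local} to $E\otimes\overline\KK$. Condition (II) descends
to $\KK$, because the formation of $P$ commutes with extension of scalars. In
case (I), $\HH$ is a union of finite \'etale $\KK$-algebras. So the Galois group
acts continuously on the profinite local $A$-algebra $\oo=R(\overline\KK)$. For
$X$ affine, $\OO_R(X)$ is also a union of finite \'etale algebras, and its
geometric points form the set $X(\oo)$. By Theorem \ref{affine}, $E(X)$ is
concentrated in degree zero and is given by the formula of Theorem
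\ref{thm2}(d).

This formula defines a theory for any $\oo$ as in (d). To see it, we may extend
scalars to $\overline\KK$. The K\"unneth formula is then clear. For $Z$ closed
in $X$, the complex with supports in $Z$ consists of the functions on the open
and closed set of points of $X(\oo)$ which reduce into $Z$. So excision follows
from Hensel's lemma. Two theories which agree on affine schemes agree
everywhere.
\end{proof}

\subsection{Jet theories}

It remains to identify the cochains in case (II).

\begin{paragr}\label{sweedler}
We need the Sweedler product of a coalgebra and an algebra (compare \cite{AJ}).
Let $\Fin$ be the category of finite sets with disjoint union. Give
$\mathcal F=\Fun(\Fin^\op,D(\KK))$ the Day convolution. Its commutative algebras
are the lax symmetric monoidal functors \cite[2.2.6.9]{HA}. Those which are
symmetric monoidal, $I\mapsto\Pi^{\otimes I}$, are the cocommutative coalgebras
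$\Pi$ in $D(\KK)$.

A commutative algebra $B$ in a $\KK$-linear presentably symmetric monoidal
$\infty$-category $\mathcal D$ gives a functor $I\mapsto B^{\otimes I}$ on
$\Fin$. This extends to a $\KK$-linear symmetric monoidal left adjoint
$L_B:\mathcal F\to\mathcal D$. We put $\Pi\triangleright B=L_B(\Pi)$. It is a
commutative algebra, with underlying object the coend of
$\Pi^{\otimes I}\otimes B^{\otimes I}$. For a complex $V$ we have, functorially
in $I$,
$$\Sym(V)^{\otimes I}=\bigoplus_n
\big(\KK[I^n]\otimes V^{\otimes n}\big)_{\mathfrak S_n}\,.$$
The Yoneda lemma thus gives
\begin{equation}\label{free}
\Pi\triangleright\Sym(V)=\Sym(\Pi\otimes V)\,.
\end{equation}
The endofunctor $\Pi\triangleright-$ of $\CAlg(\KK)$ preserves sifted colimits,
as each $B\mapsto B^{\otimes I}$ does. By \eqref{free} it preserves finite
coproducts of free algebras. Hence it preserves all colimits.
\end{paragr}

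\begin{paragr}\label{defjet}
Put $G(X)=\OO(X)\otimes_\ZZ\KK$. Let $\Pi$ be a cocommutative coalgebra in
$D(\KK)$ such that $H^*(\Pi)$ is local, and let
$\varepsilon:\Pi\triangleright G(S)\to\KK$ be a morphism of algebras. For $X$
smooth and affine, define
$$J(X)=\big(\Pi\triangleright G(X)\big)\otimes_{\Pi\triangleright G(S)}\KK\,.$$
One should think of $\Pi$ as the distributions on a formal point, of
$\varepsilon$ as a morphism from this point to $S$, and of $J(X)$ as the
functions on the space of its lifts to $X$. The \emph{infinitesimal} theories
are those given by the next proposition. Over a base which is not affine, we
apply it over an affine open subscheme $U$ and evaluate on $X_U$.
\end{paragr}

\begin{prop}\label{jettheory}
The presheaf $J$ satisfies condition \emph{(II)} with $P=H^*(\Pi)$, its maps
$\theta_X$ are bijective, and it extends to a theory.
\end{prop}

\begin{proof}
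Since $\Pi\triangleright-$ preserves colimits, $J$ satisfies the K\"unneth
formula, and $J(\AA^1)=\Sym(\Pi)$. Under \eqref{free}, addition makes $\Pi$
primitive and multiplication induces the coproduct of $\Pi$. This gives (II).

Let $X$ be standard smooth, and let $U\subset\AA^N$ be the locus where $\delta$
is invertible. The morphism
$(f_1,\dots,f_c,x_{c+1},\dots,x_N):U\to\AA^c\times\AA^{N-c}$ is \'etale. In
particular $X$ is the derived fiber of $\AA^N\to\AA^c$ over $0$, so that
$J(X)=J(\AA^N)\otimes_{J(\AA^c)}\KK$. Its cohomology is the abutment of a
spectral sequence starting from
$$\mathrm{Tor}_i^{\OO_R(\AA^c)}\big(\OO_R(\AA^N),\KK\big)\,.$$
These are modules over $\OO_R(X)$, in which $t(\delta)$ is invertible. They are
therefore unchanged if we invert $t(\delta)$ in $\OO_R(\AA^N)$. By
\eqref{etalebc} this localization is $\OO_R(U)$, which is flat over
$\OO_R(\AA^c\times\AA^{N-c})$, hence over $\OO_R(\AA^c)$. So only the term $i=0$
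remains, and $\theta_X$ is bijective. By \ref{standard} this holds for all
smooth affine $X$.

By \eqref{etalebc} again, the cohomology presheaves of $J$ on affine \'etale
$X$-schemes are direct images of quasi-coherent sheaves on $X_\sigma$. They have
no higher Nisnevich cohomology on affine schemes. Thus the Nisnevich
hypercohomology of $J$ extends $J$. It satisfies excision, and the K\"unneth
formula extends to all smooth schemes by Mayer--Vietoris.
\end{proof}

\begin{paragr}
Now let $E$ be a theory which satisfies (II). Let $\mathcal D$ be the category
of presheaves of complexes on smooth affine $S$-schemes, with the objectwise
tensor product. Both $G$ and $E$ are commutative algebras in $\mathcal D$. The
next lemma adapts the classical computation of extensions of the additive group
by the bar construction; compare \cite{Breen}.
\end{paragr}

\begin{lm}\label{primitive}
For any complex $M$, evaluation on the coordinate $x\in G(\AA^1)$ identifies the
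cohomology of $\RHom(G,E\otimes M)$ with the subspace $P\otimes H^*(M)$ of
$\HH\otimes H^*(M)$.
\end{lm}

\begin{proof}
Let $B$ be the part of positive degree of the bar complex of the additive group
$\OO$, with coefficients in $\KK$. Its term $B_n$, for $n\geq1$, is the presheaf
of vector spaces freely generated by $\AA^n$. Let $\psi$ be the endomorphism
induced by multiplication by $2$ on $\OO$. The rational homology of an abelian
group is its exterior algebra, so
$[a_1|\cdots|a_n]\mapsto a_1\wedge\dots\wedge a_n$ is a quasi-isomorphism
$$B\To\bigoplus_{n\geq1}(\Lambda^nG)[n]\,.$$
As $\psi$ acts by $2^n$ on the $n$-th summand, the cohomology of
$\RHom(G[1],E\otimes M)$ is the kernel of $\psi-2$ on
$V=H^*\RHom(B,E\otimes M)$.

The filtration of $B$ by degree gives a conditionally convergent spectral
sequence with abutment $V$. Its first page is the cobar complex of the coalgebra
$\Sym(P)$ in positive degrees, tensored with $H^*(M)$. By Koszul duality, the
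$n$-th column of the second page is $\Lambda^nP\otimes H^*(M)$, with exterior
powers in the graded sense. On it $\psi$ acts by $2^n$. So the spectral sequence
degenerates at this page, and it converges strongly
\cite[Theorem 7.1]{Boardman}.

Consequently, restriction to $B_1$ maps $V$ onto $P\otimes H^*(M)$, up to the
shift by one. Its kernel has a complete separated filtration with $\psi-2$
invertible on each graded piece. Thus $\psi-2$ is invertible on the kernel and
zero on the quotient. Its own kernel therefore maps isomorphically onto the
quotient.
\end{proof}

\begin{thm}\label{jet}
A theory $E$ which satisfies condition \emph{(II)} is infinitesimal.
\end{thm}

\begin{proof}
Let $N$ be the right adjoint of $L_G:\mathcal F\to\mathcal D$. Then $N(E)$ is
the lax symmetric monoidal functor $I\mapsto\RHom(G^{\otimes I},E)$. Put
$\Pi=\RHom(G,E)$. By Lemma \ref{primitive}, the map
$\Pi\otimes M\to\RHom(G,E\otimes M)$ is invertible for all $M$. The product of
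$E$ gives a map to the internal Hom
$$\Pi\otimes E\otimes M\To\mathbf{Hom}(G,E\otimes M)\,.$$
This is invertible too, because the value of the target at $X$ is
$$\RHom\big(G,E(X\times-)\otimes M\big)
=\RHom\big(G,E\otimes E(X)\otimes M\big)\,.$$
By induction on $n$, the product maps
$\Pi^{\otimes n}\otimes M\to\RHom(G^{\otimes n},E\otimes M)$ are invertible for
all $n\geq0$ and all $M$. So $N(E)$ is symmetric monoidal, that is, $\Pi$ is a
cocommutative coalgebra. Its coproduct is induced by the multiplication of $G$,
so $H^*(\Pi)=P$ as coalgebras.

The counit of the adjunction is a morphism of algebras
$\Pi\triangleright G\to E$. Its value at $S$ is a morphism $\varepsilon$ as in
\ref{defjet}, and we get a morphism $J\to E$. On $\AA^1$ it induces the
isomorphism $\Sym(P)\to\HH$. So $J$ and $E$ have the same ring scheme $R$, and
the morphism commutes with the maps $\theta_X$. These are bijective for $J$ by
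Proposition \ref{jettheory} and for $E$ by Theorem \ref{affine}. Hence
$J\simeq E$.
\end{proof}

\section{Finiteness, duality and comparison}

The base $S$ is arbitrary again.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm2}]
A homotopy invariant theory is of type (a), (b) or (c), by Proposition
\ref{point}, Lemma \ref{dimT} and Propositions \ref{birational} and
\ref{parity}. Any other theory is of type (d) or (e), by Corollary
\ref{profinite} and Theorem \ref{jet}.

Conversely, (a) and (b) define theories by the standard properties of motives
and of semialgebraic cohomology. For (c) there is nothing to prove. Types (d)
and (e) were treated in Corollary \ref{profinite} and Proposition
\ref{jettheory}.

Finally, the restriction $H(\AA^1)\to H(\Gm)$ is bijective in class (c). In the
other classes it takes the following form over $\overline\KK$.
$$\begin{array}{l|l|l}
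&H(\AA^1)&H(\Gm)\\ \hline
\text{motivic}&\KK&\KK\oplus\KK[1-2m],\quad m\in\ZZ\\
\text{real}&\KK&\KK\times\KK\\
\text{profinite}&\mathcal C(\oo)&\mathcal C(\oo^\times)\\
\text{infinitesimal}&\Sym(P)&\Sym(P)[t^{-1}]
\end{array}$$
In the first row, the degree is odd because the switch acts trivially on the
square of $\QQ(1)[2]$. The five classes are therefore disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A birational theory is neither profinite nor infinitesimal, so it is homotopy
invariant and $H(\Gm)=\KK$. The condition $H^1(\Gm,E)\neq0$ thus excludes
classes (b), (c) and (d). The finiteness of $H^0(\Gm,E)$ excludes (e). So $E$ is
motivic, with $m=1$ in the table. Then $F(Y)=\Phi(M(Y))^\vee$ is a mixed Weil
theory over $k$, and $\Phi(\QQ(1))$ is the dual of $H^1(\Gm,E)$.

Composing $\Phi$ with the inverse image along $\Spec k\to S$ gives property 5,
hence property 1. The effect of this functor on morphisms $M(X)\to\QQ(p)[q]$
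gives property 2. For $f:Y\to\Spec k$ smooth, let $M^c(Y)=f_*f^!\QQ$. This
motive is covariant for proper morphisms and contravariant for open immersions.
It receives a map from $M(Y)$, invertible if $Y$ is proper, and it is isomorphic
to $M(Y)^\vee(d)[2d]$ if $Y$ has pure dimension $d$; see \cite{TCMM}. We define
$H^q_c(X,E)$ as the cohomology of $\Phi(M^c(X_k))^\vee$. Properties 3 and 4
follow, since $\Phi$ preserves strong duals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Motivic and real theories have finite dimensional cohomology by Lemma
\ref{extension}, and $X(\oo)$ is finite if $\oo$ is. So (iii) implies (ii),
which implies (i). Under (i), the table excludes the infinitesimal class. In the
profinite class it shows that $\oo^\times$ is finite. As this group contains
$1+\mm$, the maximal ideal $\mm$ is finite, and so is $\oo$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
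Assume that $u$ is a quasi-isomorphism on $\Gm$ and on the open subschemes of
$S$. Then $E$ and $E'$ have the same support $s$. We may suppose that $S$ is
affine and that $\KK$ is algebraically closed. The morphism $u$ induces a
morphism of ring schemes $\varphi:R'\to R$.

Suppose first that $E$ is homotopy invariant. Then $H(\Gm)$ has dimension two.
If $E'$ were not homotopy invariant, the table would force $E'$ to be profinite
and $E$ to be real. The field $\kappa(s)$ would then be both finite and
orderable. So $E'$ is homotopy invariant, and we conclude by Proposition
\ref{point} and Lemma \ref{extension}.

Otherwise $R(\KK)$ is not the zero ring. Neither is $R'(\KK)$, so $E'$ is not
homotopy invariant. By Theorem \ref{affine}, $\varphi$ is bijective on units,
and it suffices to show that $\varphi$ is invertible. The table shows that $E$
and $E'$ lie in the same class. In the profinite class, a morphism of local
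rings which is bijective on units is bijective: if $a$ is in its kernel then
$1+a=1$, and a local ring is additively generated by its units. In the
infinitesimal class, let $\KK\oplus V$ be the square zero extension by a graded
vector space $V$. The kernel of $R(\KK\oplus V)^\times\to R(\KK)^\times$ is
$\Hom(P,V)$. So $\Hom(P',V)\to\Hom(P,V)$ is bijective for all $V$, and
$P\simeq P'$.
\end{proof}

\subsection{Examples and counter-examples}\label{secex}

\begin{ex}
Take $S=\Spec\KK$. The coalgebra $\Pi=\KK$ gives the theory $\RG(X,\OO)$. The
continuous dual of $\KK[[z]]$ gives the derived functions on the arc space of
$X$. The dual of the exterior algebra on a generator of degree $-1$ gives Hodge
cohomology $\bigoplus_i\RG(X,\Omega^i)[-i]$. The last theory has
$H^1(\Gm)\neq0$, and is infinite dimensional on $\AA^1$. So the condition on
$H^0(\Gm)$ is needed in Theorem \ref{thm1}.

Over $S=\Spec\ZZ$, the functions on $X(\mathbf F_p)$ and the singular cochains
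of $X(\mathbf R)$ are theories with finite dimensional cohomology. In both,
$H^0(\mathbf P^1)\neq0$ and $H^2(\mathbf P^1)=0$, so Poincar\'e duality fails in
the form stated. Thus the condition on $H^1(\Gm)$ is needed as well.
\end{ex}

\begin{ex}\label{exbir}
Take $S=\Spec\CC$ and $\KK=\CC$. For $X$ smooth and connected, let $\omega(X)$
be the space of $1$-forms which extend to a smooth compactification. It is
functorial in $X$, it does not change on passing to a dense open subset, and
$\omega(X\times Y)=\omega(X)\oplus\omega(Y)$. Put $B(X)=\Sym\omega(X)$ in degree
zero, and extend $B$ to all smooth schemes by taking products over the connected
components. Excision holds because, for $X$ connected, a closed subset is either
$X$ or nowhere dense. So $B$ is a birational theory.

It is infinite dimensional on an elliptic curve, although $B(\Gm)=\CC$. The
inclusion of the theory $X\mapsto\CC^{\pi_0(X)}$ in $B$ is bijective on $S$ and
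on $\Gm$, but is not an isomorphism. Theorems \ref{thm3} and \ref{thm4} thus
fail for birational theories.
\end{ex}

\begin{ex}
With the same notation, put $E(X)=\RG_{\mathit{dR}}(X)\otimes B(X)$ for $X$
connected, and extend by products. This presheaf satisfies the dimension,
homotopy and stability axioms, the K\"unneth formula, and Mayer--Vietoris for
open coverings. It is infinite dimensional on an elliptic curve. So Zariski
descent cannot replace excision in Theorem \ref{thm1}, even in the presence of
the other four axioms of \cite{CD}.
\end{ex}

\begin{ex}
Over a base of positive dimension, it is essential that $\KK$ be a field.
Relative de Rham cohomology over $S=\Spec\QQ[z]$ satisfies the $\QQ[z]$-linear
versions of all five axioms. Its value on $S-\{0\}$ is $\QQ[z,z^{-1}]$, which is
not a finitely generated module.

Nor can the open subschemes of $S$ be omitted from Theorem \ref{thm4}. Over a
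complete discrete valuation ring of mixed characteristic with perfect residue
field, the specialization map of \cite[3.2.5]{CD} goes from the de Rham
cohomology of the generic fiber to Monsky--Washnitzer cohomology. It is
bijective on $\Gm$, but these two theories have different supports.
\end{ex}

\end{document}
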